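\documentclass[10pt,DIV=11,a4paper]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\init}{\mathrm{in}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\sgn}{sgn}

\title{The optimal duality lemma for reaction-diffusion and cross-diffusion systems and the sharp constant in parabolic maximal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact range of the duality lemma, that is, of the $L^p$ theory of
$\partial_t u=\Delta(\mu u)$ and $\partial_t w-\mu\Delta w=f$ with a measurable
coefficient $a\le\mu\le b$. In every dimension, the estimates hold if and only if
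$|1-2/p|<\sqrt{a/b}$. The main step is the sharp inequality
$\|\partial_t w+\Delta w\|_p\le(p^*-1)\|\partial_t w-\Delta w\|_p$, where
$p^*=\max(p,p')$, which we prove for generators of symmetric contraction semigroups.
We also obtain the weak-type endpoint and the optimal exponent for
$\partial_t u=\Delta(\mu u^m)$, with applications to reaction-diffusion systems and to the
Shigesada-Kawasaki-Teramoto system with any number of species. An appendix records
that the method also gives the norm of the Beurling-Ahlfors transform.
\end{abstract}

\section{Introduction}

A large part of the existence theory for reaction-diffusion and cross-diffusion
systems rests on the linear problem
\begin{equation}\label{eq:u}
  \partial_t u-\Delta(\mu u)=0,\qquad
  \nabla(\mu u)\cdot\vec n=0\ \text{ on }\partial\Omega,\qquad u(0,\cdot)=u_\init .
\end{equation}
It is satisfied by the total density of a reaction-diffusion system that conserves
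mass. Up to reaction terms, it is also satisfied by the cross-diffusing species in the
triangular Shigesada-Kawasaki-Teramoto (SKT) system \cite{SKT,BDD}. The coefficient
$\mu=\mu(t,x)$ depends on the solution, and all one knows about it is that
\begin{equation}\label{eq:mu}
  a\le\mu\le b\qquad\text{for some constants }0<a<b .
\end{equation}
The function $w:=\int_0^t\mu u$ satisfies $u=u_\init+\Delta w$ and solves
\begin{equation}\label{eq:w}
  \partial_t w-\mu\,\Delta w=f,\qquad
  \nabla w\cdot\vec n=0\ \text{ on }\partial\Omega,\qquad w(0,\cdot)=0,
\end{equation}
with $f=\mu u_\init$. We take this as the meaning of \eqref{eq:u}. Problem
\eqref{eq:w} is also the adjoint of \eqref{eq:u}, after reversing time.

Throughout, $\Omega\subset\R^d$ is a bounded $C^2$ domain, $Q_T:=(0,T)\times\Omega$,
and $\|\cdot\|_p$ is the norm of $L^p(Q_T)$. We write $\W_p$ for the space of
functions $w$ with $w,\partial_tw,\nabla^2w\in L^p(Q_T)$ that satisfy the boundary and
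initial conditions in \eqref{eq:w}.

The \emph{duality lemma} of Pierre and Schmitt \cite{PS} bounds $u$ in $L^2(Q_T)$.
Ca\~nizo, Desvillettes and Fellner \cite{CDF} improved this to $L^p(Q_T)$ under a
smallness condition on $b-a$. Their condition involves the best constant of maximal
regularity for the heat equation, whose value was known only for $p=2$. For general $a$
and $b$ it yields an unspecified exponent $p>2$, and it is in this form that the lemma
enters the work of Bouton, Desvillettes and Dietert \cite{BDD} on the triangular SKT
system. In the other direction, the examples of \cite{PS} show that some restriction on
$p$ is needed. Krylov \cite{K16} showed that, even for $d=1$, solvability in Sobolev
spaces can fail when $p<3/2$ or $p>3$.

Our main result gives the exact range.

\begin{thm}\label{thm:range}
Let $d\ge1$ and $1<p<\infty$.
\begin{enumerate}
\item[(i)] Assume that
\begin{equation}\label{eq:range}
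  \delta:=\sqrt{\frac ab}-\Big|1-\frac2p\Big|>0 .
\end{equation}
Then for every measurable $\mu$ satisfying \eqref{eq:mu} and every $f\in L^p(Q_T)$,
problem \eqref{eq:w} has a unique solution $w\in\W_p$, and
\[
  \|\partial_tw\|_p\le\frac{\|f\|_p}{\delta},\qquad
  \sqrt{ab}\,\|\Delta w\|_p\le\frac{\|f\|_p}{\delta}.
\]
In particular, the solution of \eqref{eq:u} satisfies
$\|u\|_p\le\frac{b}{a\delta}\,T^{1/p}\,\|u_\init\|_{L^p(\Omega)}$.
\item[(ii)] If $\delta\le0$, then no estimate $\|\partial_tw\|_p\le C\|f\|_p$ holds with
$C$ independent of $\mu$, even for smooth $\mu$ and $f$.
\end{enumerate}
\end{thm}

Condition \eqref{eq:range} reads $p_-<p<p_+$, where
\[
  p_\pm:=\frac{2\sqrt b}{\sqrt b\mp\sqrt a}.
\]
It does not depend on the dimension or on the domain. It shows that $p=2$ is the only
exponent that is valid for all ratios $b/a$, which closes the gap left in \cite{K16}.
When $d=1$, \eqref{eq:u} is the equation for the derivative of a solution of
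$\partial_tv=\partial_x(\mu\,\partial_xv)$. Theorem~\ref{thm:range} is thus a parabolic
counterpart of Astala's theorem \cite{Astala} on planar elliptic equations, and of its
optimality \cite{AFS}.
\medskip

For nonnegative solutions we can reach the endpoint and allow nonlinear diffusion. We
say that $(u,P)$ satisfies
\begin{equation}\label{eq:sub}
  \partial_tu-\Delta P\le0,\qquad \nabla P\cdot\vec n=0\ \text{ on }\partial\Omega,
  \qquad u(0,\cdot)=u_\init,
\end{equation}
if $u,P\in L^2(Q_T)$, $u_\init\in L^2(\Omega)$, $w:=\int_0^tP\in\W_2$, and
$\Delta w=u-u_\init-\int_0^tg$ for some $g\in L^2(Q_T)$ with $g\le0$. For $m\ge1$ and
$p>m+1$, we set
\[
  \Theta_m(p):=\Big(1-\frac{m+1}p\Big)^{m+1}\Big(\frac{p-1}{p-m}\Big)^{m-1}.
\]
This function of $p$ increases from $0$ to $1$ (see Section~\ref{sec:level}).

\begin{thm}\label{thm:nonlinear}
Let $d\ge1$, $m\ge1$, $0<a<b$, and define $p>m+1$ by $\Theta_m(p)=a/b$.
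\begin{enumerate}
\item[(i)] Let $(u,P)$ satisfy \eqref{eq:sub}. Assume that $u\ge0$ and that, for some
$N>0$,
\[
  0\le u_\init\le N,\qquad a\,u^m\le P\le b\,\max(u,N)^m .
\]
Then $|\{u>R\}|\le C R^{-p}$ for all $R>0$, where $C$ depends only on $m,a,b,N$ and
an upper bound for $|Q_T|$. In particular, $u$ is bounded in $L^r(Q_T)$ for all $r<p$.
\item[(ii)] There are smooth positive solutions of $\partial_tu=\Delta(\mu u^m)$ with
$a<\mu<b$, such that $u=1$ and $\mu$ is constant outside a compact subset of $Q_T$, and
such that $\|u\|_p$ is arbitrarily large. If $m=1$, then $p=p_+$, and there is a
single measurable $\mu$ satisfying \eqref{eq:mu} for which the solution of \eqref{eq:u}
with $u_\init=1$ is not in $L^{p_+}(Q_T)$.
\end{enumerate}
\end{thm}

The classical duality argument gives the exponent $m+1$, see \cite{LP,LM}.
\medskip

We give three consequences. The first concerns the SKT system with $n$ species,
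\begin{equation}\label{eq:skt}
  \partial_tu_i-\Delta\Big[\Big(d_i+\sum_{j=1}^na_{ij}u_j\Big)u_i\Big]=f_i(u_1,\dots,u_n),
  \qquad i=1,\dots,n,
\end{equation}
with homogeneous Neumann boundary conditions. For $n\ge3$, the known entropy estimates
require algebraic conditions on the matrix $(a_{ij})$, see \cite{CDJ,DH}. No such
condition is needed below.

\begin{proposition}\label{prop:skt}
Let $d_i>0$, $a_{ij}\ge0$ and $a_{ii}>0$, and assume that $f_i\le r u_i$ for some
$r\ge0$. Let $a$ and $b$ be the minimum and the maximum of $\sum a_{ij}\xi_i\xi_j$ over
$\{\xi_i\ge0,\ \sum\xi_i=1\}$. Let $p>3$ satisfy
\[
  \Big(1-\frac3p\Big)^3\,\frac{p-1}{p-2}<\frac ab .
\]
Then every nonnegative classical solution of \eqref{eq:skt} on $[0,T]$ is bounded in
$L^p(Q_T)$. The bound depends only on $p$, $|\Omega|$, the coefficients, and upper bounds
for $T$ and for the initial data.
\end{proposition}

Some $p>3$ is always admissible, and $p=4$ is admissible when $b/a\le42$.
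The second consequence concerns reaction-diffusion systems
\begin{equation}\label{eq:rd}
  \partial_tu_i-d_i\Delta u_i=f_i(u_1,\dots,u_n),\qquad
  \nabla u_i\cdot\vec n=0\ \text{ on }\partial\Omega,\qquad i=1,\dots,n .
\end{equation}
We refer to \cite{Pierre} for their history and to \cite{FMT,BDD} for the quadratic case.

\begin{proposition}\label{prop:rd}
Let $d\ge1$ and $d_i>0$. Let the $f_i$ be locally Lipschitz and satisfy, for
nonnegative arguments,
\[
  f_i\ge0\ \text{ when }u_i=0,\qquad \sum_i\beta_if_i\le0,\qquad |f_i|\le K(1+|u|)^q,
\]
for some $\beta_i>0$, $K>0$ and $q\ge2$. Assume that
\[
  \sqrt{\frac{\min_i d_i}{\max_i d_i}}>1-\frac2q .
\]
Then, for nonnegative initial data in $C^2(\overline\Omega)$ compatible with the boundary
condition, \eqref{eq:rd} has a global nonnegative strong solution: there is $s>1$ such that
$\partial_tu_i$, $\Delta u_i$ and $f_i(u)$ belong to $L^s(Q_T)$ for all $T>0$.
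\end{proposition}

For cubic systems it is therefore enough, in any dimension, that the ratio of any two
diffusion rates be less than $9$.

\begin{remark}
Propositions~\ref{prop:skt} and~\ref{prop:rd} do not assert that solutions are bounded,
and we do not claim that their conditions are necessary for these particular systems.
What is optimal is the information that mass conservation alone provides, see
Remark~\ref{rem:mass}.
\end{remark}

The third consequence is a maximum principle for \eqref{eq:w}. For general operators in
non-divergence form, Krylov \cite{K76} bounds $\|w\|_\infty$ by $\|f\|_{d+1}$. For
\eqref{eq:w}, the range $p>1+d/2$ is obtained in \cite{BDD} under the additional
assumption $\partial_tw\ge0$. We show that for the supremum bound this assumption can be
dropped, except when $d=1$ and $b>9a$.

\begin{proposition}\label{prop:abp}
Let $1<p<\infty$. The estimate $\|w\|_\infty\le C\|f\|_p$ holds for all solutions
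$w\in\W_2$ of \eqref{eq:w}, with $C$ independent of $\mu$ satisfying \eqref{eq:mu}, if and
only if $p>\max(1+d/2,\,p_-)$.
\end{proposition}

\medskip
The key step towards Theorem~\ref{thm:range} is a sharp inequality for the heat equation
with constant coefficient. It uses very little about the Laplacian. We set
$p^*:=\max(p,\frac p{p-1})$.

\begin{thm}\label{thm:sharp}
Let $\Omega$ be any finite measure space. Let $A$ be a nonnegative self-adjoint operator on
the real space $L^2(\Omega)$ such that $\ee^{-tA}$ is a contraction for the $L^1$ norm for
all $t>0$. Let $f\in L^2(Q_T)$, and let $w$ solve $\partial_tw+Aw=f$, $w(0)=0$. Then, for
$1<p<\infty$,
\begin{equation}\label{eq:sharp}
  \|\partial_tw-Aw\|_p\le(p^*-1)\,\|f\|_p ,
\end{equation}
and, for $\lambda>0$,
\begin{equation}\label{eq:weak}
  \lambda\,\big|\{\max(|\partial_tw|,|Aw|)>\lambda\}\big|\le\|f\|_1 .
\end{equation}
When $-A$ is the Neumann Laplacian of a bounded $C^2$ domain, the constant $p^*-1$ is
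optimal, whatever the dimension, the domain and $T$.
\end{thm}

With an unspecified constant, \eqref{eq:sharp} is Lamberton's theorem \cite{Lamberton}.
The number $p^*-1$ is Burkholder's constant for martingale transforms \cite{B84}.
Inequality \eqref{eq:sharp} is the parabolic analogue of the conjecture of Iwaniec
\cite{Iwaniec} on the Beurling-Ahlfors transform.

\begin{remark}
The estimates of Theorem~\ref{thm:range}(i) are deduced from \eqref{eq:sharp} alone. They
therefore also hold for Dirichlet conditions, fractional Laplacians and Laplacians of
finite graphs, with the same range of $p$ and the same constants.
\end{remark}

Theorem~\ref{thm:nonlinear}(i) follows from a version of the duality lemma on level sets.
We state it separately because it contains no assumption relating $P$ to $u$.

\begin{proposition}\label{prop:level}
Let $(u,P)$ satisfy \eqref{eq:sub}. Then, for all $\alpha,\beta\in\R$,
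\begin{equation}\label{eq:level}
  \iint_{\{u>\alpha\}\cup\{P>\beta\}}(u-\alpha)(P-\beta)
  \le\iint_{Q_T}(u_\init-\alpha)_+\,(P-\beta)_+ .
\end{equation}
\end{proposition}

For nonnegative $u$, $P$, $u_\init$ and $\alpha=\beta=0$, this is the classical
estimate $\iint uP\le\iint u_\init P$.
\medskip

Several ingredients come from other areas. We truncate solutions by means of an obstacle
problem, that is, by partial balayage \cite{GS}. The use of such a truncation in place of
the Calder\'on-Zygmund decomposition is due to Ouyang, Spector and Stockdale \cite{OSS},
who obtained weak-type bounds for Riesz transforms; \eqref{eq:weak} is a parabolic
version of their result. The function $\Lambda$ of Section~\ref{sec:burkholder} and its
link with $L^p$ inequalities come from \cite{B91,S90,BMS}. Proposition~\ref{prop:level}
is modelled on \v Sver\'ak's quasiconvex functions \cite{S92}. The counterexamples use
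staircase laminates as in \cite{AFS}; see also \cite{GMS} for related lower bounds on
Fourier multipliers.
\medskip

Section~\ref{sec:max} proves the inequalities of Theorem~\ref{thm:sharp} and
Theorem~\ref{thm:range}(i). Section~\ref{sec:level} proves Proposition~\ref{prop:level}
and Theorem~\ref{thm:nonlinear}(i). The optimality statements of the three theorems are
established in Section~\ref{sec:opt}, and the applications in Section~\ref{sec:app}.
Appendix~\ref{sec:beurling} contains the elliptic version of the argument.

\section{Maximal regularity and the heat equation with rough scalar coefficient}
\label{sec:max}

\subsection{An obstacle problem}

In this subsection and the next, $\Omega$ and $A$ are as in Theorem~\ref{thm:sharp}. Let
$\W$ be the space of $w\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;D(A))$ with $w(0)=0$. By the
spectral theorem, $\partial_t+A$ is an isomorphism from $\W$ onto $L^2(Q_T)$, and
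\begin{equation}\label{eq:energy}
  \iint_{Q_T}\partial_tw\,Aw=\tfrac12\|A^{1/2}w(T)\|_{L^2(\Omega)}^2\ge0
  \qquad\text{for }w\in\W .
\end{equation}

\begin{lemma}\label{lem:obstacle}
Let $f,c_1,c_2\in L^2(Q_T)$ with $c_1\le0\le c_2$. There exist $\psi\in\W$ and
$\sigma\in L^2(Q_T)$ such that
\[
  \partial_t\psi+A\psi+\sigma=f,\qquad c_1\le\sigma\le c_2,\qquad
  \sigma=c_2\ \text{ on }\{\psi>0\},\qquad \sigma=c_1\ \text{ on }\{\psi<0\}.
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $\psi_\varepsilon\in\W$ solve the equation with
$\sigma_\varepsilon:=\max(c_1,\min(\psi_\varepsilon/\varepsilon,c_2))$, which is a Lipschitz
function of $\psi_\varepsilon$. The family $\sigma_\varepsilon$ is bounded in $L^2(Q_T)$, so
$\psi_\varepsilon$ is bounded in $\W$.

The function $\psi_\varepsilon-\varepsilon\sigma_\varepsilon$ is positive only where
$\sigma_\varepsilon=c_2$, and negative only where $\sigma_\varepsilon=c_1$. Hence, for
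$\varepsilon,\eta>0$,
\[
  (\sigma_\varepsilon-\sigma_\eta)(\psi_\varepsilon-\psi_\eta)\ge
  (\sigma_\varepsilon-\sigma_\eta)(\varepsilon\sigma_\varepsilon-\eta\sigma_\eta).
\]
Testing the difference of the two equations with $\psi_\varepsilon-\psi_\eta$ gives
$\|\psi_\varepsilon-\psi_\eta\|_2^2\le C(\varepsilon+\eta)$. Along a subsequence,
$\psi_\varepsilon\to\psi$ almost everywhere and weakly in $\W$, and
$\sigma_\varepsilon\rightharpoonup\sigma$ in $L^2(Q_T)$. On $\{\psi>0\}$ we have
$\sigma_\varepsilon\to c_2$ almost everywhere, and on $\{\psi<0\}$ we have
$\sigma_\varepsilon\to c_1$.
\end{proof}

We also need Kato's inequality, including its contribution from the zero set.

\begin{lemma}\label{lem:kato}
For $\psi\in D(A)$, we have
$\displaystyle\int_{\{\psi\ne0\}}\sgn(\psi)\,A\psi-\int_{\{\psi=0\}}|A\psi|\ge0$.
\end{lemma}

\begin{proof}
We have $\ee^{-\varepsilon A}\psi=\psi-\varepsilon A\psi+o(\varepsilon)$ in $L^2(\Omega)$,
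hence in $L^1(\Omega)$. Since the semigroup contracts the $L^1$ norm,
\[
  \|\psi\|_{L^1(\Omega)}-\|\psi-\varepsilon A\psi\|_{L^1(\Omega)}\ge o(\varepsilon).
\]
We divide by $\varepsilon$ and let $\varepsilon\downarrow0$, using dominated convergence.
\end{proof}

\subsection{The main integral inequality}\label{sec:burkholder}

For $\xi,\eta\ge0$, we set
\[
  \Lambda(\xi,\eta):=
  \begin{cases}\xi^2-\eta^2&\text{if }\xi+\eta\le1,\\ 2\xi-1&\text{if }\xi+\eta>1.\end{cases}
\]
The difference of the two expressions is $(1-\xi)^2-\eta^2$. Therefore
\begin{equation}\label{eq:Lambda}
  \Lambda(\xi,\eta)\ge2\xi-1\quad\text{for all }\xi,\eta,\qquad\qquad
  \Lambda(\xi,\eta)\ge\xi^2-\eta^2\quad\text{if }\xi\le1 .
\end{equation}

\begin{lemma}\label{lem:Lp}
Let $\xi,\eta$ be nonnegative square integrable functions on a finite measure space, such
that $\int\Lambda(\xi/s,\eta/s)\ge0$ for all $s>0$. Then
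$\|\eta\|_{L^p}\le\frac1{p-1}\|\xi\|_{L^p}$ for $1<p<2$.
\end{lemma}

\begin{proof}
Splitting the integral at $s=\xi+\eta$, we find
\[
  \int_0^\infty s^{p-1}\Lambda\Big(\frac\xi s,\frac\eta s\Big)\,\dd s
  =\frac2{p(2-p)}\Big(\frac\xi{p-1}-\eta\Big)(\xi+\eta)^{p-1}.
\]
The same integral with $|\Lambda|$ is at most $C_p(\xi+\eta)^p$, so Fubini's theorem
applies. As $p^*-1=\frac1{p-1}$, it gives $\int(\eta-(p^*-1)\xi)(\xi+\eta)^{p-1}\le0$. We
conclude with Burkholder's elementary inequality \cite{B91}, valid for all $\xi,\eta\ge0$:
\[
  \eta^p-(p^*-1)^p\xi^p\le
  p\Big(1-\frac1{p^*}\Big)^{p-1}\big(\eta-(p^*-1)\xi\big)(\xi+\eta)^{p-1}.\qedhere
\]
\end{proof}

For real $X,Y$, we now define
\[
  \ell(X,Y):=\Lambda\Big(\frac{|X+Y|}2,\frac{|X-Y|}2\Big)=
  \begin{cases}XY&\text{if }\max(|X|,|Y|)\le1,\\ |X+Y|-1&\text{otherwise.}\end{cases}
\]
This function is continuous and $1$-Lipschitz in $Y$. By \eqref{eq:Lambda}, we have
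$\ell\ge|X+Y|-1$ everywhere, and $\ell\ge XY$ when $|X+Y|\le2$.

\begin{proposition}\label{prop:key}
For every $w\in\W$, we have $\displaystyle\iint_{Q_T}\ell(\partial_tw,Aw)\ge0$.
\end{proposition}

\begin{proof}
Let $f:=\partial_tw+Aw$, and let $(\psi,\sigma)$ be given by Lemma~\ref{lem:obstacle} with
$c_1=-2$ and $c_2=2$. The truncated function $v:=w-\psi\in\W$ satisfies
\[
  \partial_tv+Av=\sigma,\qquad|\sigma|\le2 .
\]
Let $E:=\{\psi\ne0\}$. For almost every $x$, the function $\psi(\cdot,x)$ is absolutely
continuous. Hence, almost everywhere, $\partial_t|\psi|=\sgn(\psi)\,\partial_t\psi$ on $E$
and $\partial_t\psi=\partial_t|\psi|=0$ outside $E$.

Outside $E$, we have $\partial_tw=\partial_tv$ and $Aw=Av+A\psi$. The Lipschitz property of
$\ell$ and the bound $|\partial_tv+Av|\le2$ give
\[
  \ell(\partial_tw,Aw)\ge\ell(\partial_tv,Av)-|A\psi|\ge\partial_tv\,Av-|A\psi| .
\]
On $E$, we have $\sigma=2\sgn(\psi)$ and $\partial_tv\,Av\le\sigma^2/4=1$. Therefore
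\[
  \ell(\partial_tw,Aw)\ge\sgn(\psi)f-1=\partial_t|\psi|+\sgn(\psi)A\psi+1
  \ge\partial_t|\psi|+\sgn(\psi)A\psi+\partial_tv\,Av .
\]
In both cases,
\[
  \ell(\partial_tw,Aw)\ge\partial_tv\,Av+\partial_t|\psi|
  +\big(\mathbf 1_E\sgn(\psi)A\psi-\mathbf 1_{E^c}|A\psi|\big).
\]
Each of the three terms has a nonnegative integral over $Q_T$: the first by
\eqref{eq:energy}, the second because $\psi(0)=0$, and the third by Lemma~\ref{lem:kato}.
\end{proof}

\subsection{Conclusion of the \texorpdfstring{$L^p$}{Lp} estimates}

\begin{proof}[Proof of \eqref{eq:sharp} and \eqref{eq:weak}]
We write
\[
  Sf:=\partial_tw-Aw=f-2A\int_0^t\ee^{-(t-s)A}f(s)\,\dd s .
\]
For $p=2$, \eqref{eq:sharp} follows from \eqref{eq:energy}. For $1<p<2$, we apply
Proposition~\ref{prop:key} to $w/s$ for all $s>0$, and then Lemma~\ref{lem:Lp} with
$\xi=|f|/2$ and $\eta=|Sf|/2$. Since $A$ is self-adjoint, the adjoint of $S$ is the
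conjugate of $S$ by the reflection $t\mapsto T-t$. The norms of $S$ on $L^p$ and $L^{p'}$
are thus equal, which settles the case $p>2$.

Finally, $\ell(X,Y)\le|X+Y|-\mathbf 1_{\{\max(|X|,|Y|)>1\}}$, so that \eqref{eq:weak}
follows from Proposition~\ref{prop:key} applied to $w/\lambda$.
\end{proof}

From now on, $\Omega$ is again a bounded $C^2$ domain.

\begin{proof}[Proof of Theorem~\ref{thm:range}(i)]
Let $c:=\sqrt{ab}$, and let $A:=-c\Delta$ with the Neumann condition. By the classical
$L^p$ theory, $w\mapsto F:=\partial_tw-c\Delta w$ is an isomorphism from $\W_p$ onto
$L^p(Q_T)$. By density, \eqref{eq:sharp} holds on all of $L^p(Q_T)$. We have
\begin{equation}\label{eq:recover}
  \partial_tw=\tfrac12(SF+F),\qquad c\,\Delta w=\tfrac12(SF-F).
\end{equation}
Problem \eqref{eq:w} is therefore equivalent to
\begin{equation}\label{eq:beltrami}
  F-\kappa\,SF=(1-\kappa)f,\qquad\text{where}\quad
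  \kappa:=\frac{\mu-c}{\mu+c},\qquad
  |\kappa|\le k:=\frac{\sqrt b-\sqrt a}{\sqrt b+\sqrt a}.
\end{equation}
Since $|1-2/p|=1-2/p^*$ and $\sqrt{a/b}=\frac{1-k}{1+k}$, we find
\[
  \delta=\frac2{p^*}\cdot\frac{1-k(p^*-1)}{1+k}.
\]
When $\delta>0$, the operator $\kappa S$ has norm at most $k(p^*-1)<1$ on $L^p(Q_T)$.
Equation \eqref{eq:beltrami} then has a unique solution, and
$\|F\|_p\le\frac2{p^*\delta}\|f\|_p$. By \eqref{eq:recover}, both $\|\partial_tw\|_p$ and
$c\|\Delta w\|_p$ are at most $\frac{p^*}2\|F\|_p$, which gives the two estimates. For
\eqref{eq:u}, we take $f=\mu u_\init$ and use $u=\partial_tw/\mu$.
\end{proof}

\section{Duality estimates on level sets}\label{sec:level}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Let $\Phi(X,Y):=XY\,\mathbf 1_{\{\max(X,Y)>0\}}$. The left-hand side of \eqref{eq:level} is
$\iint\Phi(P-\beta,u-\alpha)$. With $w$ and $g$ as in the definition of \eqref{eq:sub}, we set
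\[
  W:=w-\beta t,\qquad h:=(\alpha-u_\init)_+-\int_0^tg,
\]
so that $h\ge0$ and $\partial_th\ge0$. We further set
\[
  X:=\partial_tW=P-\beta,\qquad Y:=\Delta W-h=u-\alpha-(u_\init-\alpha)_+ .
\]
For $e\ge0$, we have $\Phi(X,Y+e)\le\Phi(X,Y)+eX_+$, because $\Phi=XY$ for $X>0$ and
$\Phi=XY_+$ for $X\le0$. It is thus enough to prove that $\iint\Phi(X,Y)\le0$.

We apply Lemma~\ref{lem:obstacle} backwards in time, with $A=-\Delta$, $f=X+Y$,
$c_1=\min(f,0)$ and $c_2=0$. This gives $\psi$ and $\sigma\le0$ such that
\[
  -\partial_t\psi-\Delta\psi+\sigma=X+Y,\qquad\psi(T)=0,\qquad
  \sigma=0\ \text{ on }\{\psi>0\}.
\]
On $\{\psi<0\}$ we have $f-\sigma=f_+\ge0$, so testing with the negative part of $\psi$
shows that $\psi\ge0$. Let $\tilde X:=X+\partial_t\psi$ and $\tilde Y:=Y+\Delta\psi$, so
that $\tilde X+\tilde Y=\sigma$. We claim that
\begin{equation}\label{eq:pointwise}
  \Phi(X,Y)\le XY-\tilde X\tilde Y\qquad\text{a.e.\ in }Q_T .
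\end{equation}
On $\{\psi>0\}$, we have $\tilde X\tilde Y=-\tilde X^2\le0$, while $\Phi(X,Y)\le XY$ always
holds. On $\{\psi=0\}$, both $\partial_t\psi$ and $\Delta\psi$ vanish almost everywhere,
because $\partial_t\psi$ and $\nabla^2\psi$ are in $L^2$. There the right-hand side of
\eqref{eq:pointwise} is zero, and $X+Y=\sigma\le0$ implies $\Phi(X,Y)\le0$. This proves the
claim.

It remains to integrate \eqref{eq:pointwise}. We have
\begin{align*}
  \iint(XY-\tilde X\tilde Y)
  &=-\iint(\partial_tW\,\Delta\psi+\Delta W\,\partial_t\psi)
    -\iint\partial_t\psi\,\Delta\psi+\iint h\,\partial_t\psi\\
  &=\Big[\int_\Omega\nabla W\cdot\nabla\psi\Big]_0^T
    -\frac12\int_\Omega|\nabla\psi(0)|^2-\int_\Omega h(0)\psi(0)-\iint\partial_th\;\psi .
\end{align*}
The bracket vanishes since $W(0)=0$ and $\psi(T)=0$. The other three terms are nonpositive.
\end{proof}

For $m\ge1$ and $p>m+1$, we introduce
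\[
  \nu:=p-m-1,\qquad\theta_1:=\frac{\nu(\nu+1)}{p(p-1)},\qquad
  \theta_2:=\frac{\nu(p-1)}{p(\nu+1)},
\]
so that $\Theta_m(p)=\theta_1\theta_2^m$. The formulas
$\theta_1=\frac{p-m-1}{p-1}\cdot\frac{p-m}p$ and
$1-\theta_2=\frac1p\big(1+\frac{p-1}{p-m}\big)$ show that $\theta_1$ and $\theta_2$ increase
from $0$ to $1$ with $p$. Moreover $1-\theta_1=\frac{m(p+\nu)}{p(p-1)}$ and
$1-\theta_2=\frac{p+\nu}{p(\nu+1)}$, which gives the identity
\begin{equation}\label{eq:identity}
  \frac m{1-\theta_1}+\frac1{1-\theta_2}=p .
\end{equation}
When $\Theta_m(p)=a/b$, we set
\begin{equation}\label{eq:c}
  c:=a/\theta_1=b\,\theta_2^m\in(a,b).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}(i)]
Taking $\alpha=\beta=0$ in \eqref{eq:level} gives $\iint uP\le N\iint P$. Since
$P\le\frac{uP}{2N}+b(2N)^m$, we deduce that $\iint P\le2b(2N)^m|Q_T|$.

Let $v:=(P/c)^{1/m}$. We take $\alpha=s$ and $\beta=cs^m$ in \eqref{eq:level}, multiply by
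$s^{\nu-1}$ and integrate over $0<s<R$. This gives
\begin{equation}\label{eq:J}
  \iint_{Q_T}J_R\le\frac{N^{\nu+1}}{c\,\nu(\nu+1)}\iint_{Q_T}P\le C,\qquad
  J_R:=\int_0^{\min(R,\max(u,v))}(u-s)(v^m-s^m)\,s^{\nu-1}\,\dd s .
\end{equation}
Where $u<N$, the function $v$ is bounded, so $J_R\ge-C$ uniformly in $R$.

Consider a point where $u\ge N$. By \eqref{eq:c}, we have $v^m\ge\theta_1u^m$ and
$u\ge\theta_2v$ there. A direct computation yields
\[
  J_\infty=\frac{u^{\nu+1}(v^m-\theta_1u^m)}{\nu(\nu+1)}\quad\text{if }u\ge v,\qquad\qquad
  J_\infty=\frac{m\,v^{p-1}(u-\theta_2v)}{\nu(p-1)}\quad\text{if }v\ge u .
\]
Hence $J_\infty\ge0$. The integrand in $J_R$ is nonpositive for $s$ between $u$ and $v$.
For $R\ge\min(u,v)$, it follows that $J_R\ge J_\infty\ge0$. For $R\le\min(u,v)$, we have
\[
  J_R\ge\int_0^R(R-s)(R^m-s^m)\,s^{\nu-1}\,\dd s=c_0R^p,\qquad c_0=c_0(m,p)>0 .
\]
Estimate \eqref{eq:J} therefore gives $R^p\,|\{u\ge N,\ \min(u,v)\ge R\}|\le C$. This
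proves the theorem, because $\min(u,v)\ge\theta_1^{1/m}u$ on $\{u\ge N\}$.
\end{proof}

\section{Optimality of the exponents and of the constant}\label{sec:opt}

Let $\Theta_m(p)=a/b$, and consider the open set
\[
  \mathcal C:=\{(u,P)\in\R^2:\ u>0,\ au^m<P<bu^m\}.
\]
Its horizontal and vertical sections are intervals. Given a constant state
$z=(u,P)\in\mathcal C$ and a bounded open set $O\subset\R^{1+d}$, we call
$\varphi\in C_c^\infty(O)$ \emph{admissible} if $z+(\Delta\varphi,\partial_t\varphi)$ takes
its values in $\mathcal C$. When $O$ is an open box, we define
\[
  G(z):=\sup_{\varphi\text{ admissible}}\ \frac1{|O|}\iint_O(u+\Delta\varphi)^p
  \ \in[u^p,\infty].
\]
Translations and the rescalings $\varphi\mapsto r^2\varphi(t/r^2,x/r)$ preserve the values
of $(\Delta\varphi,\partial_t\varphi)$. Every bounded open set can be filled, up to an
arbitrarily small measure, by finitely many disjoint rescaled copies of a given box. Hence
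$G$ does not depend on the box, and the same supremum over any bounded open set is at least
$G(z)$. The change $\varphi\mapsto r\varphi(r^{m-1}t,x)$ then shows that
\begin{equation}\label{eq:homog}
  G(ru,r^mP)=r^pG(u,P)\qquad\text{for }r>0 .
\end{equation}

\begin{lemma}\label{lem:concave}
Let $z_1,z_2\in\mathcal C$ lie on the same horizontal or vertical line, and let
$z=\lambda z_1+(1-\lambda)z_2$ with $0<\lambda<1$. Then
$G(z)\ge\lambda G(z_1)+(1-\lambda)G(z_2)$.
\end{lemma}

\begin{proof}
Assume first that $z_i=(u_i,P)$, and fix $\varepsilon>0$. Choose a smooth $1$-periodic
function $\gamma$ with zero mean and values between $u_1-u$ and $u_2-u$, which equals
$u_1-u$ on an interval of length $\lambda(1-\varepsilon)$ and $u_2-u$ on an interval of
length $(1-\lambda)(1-\varepsilon)$. Let $\Gamma$ be periodic with $\Gamma''=\gamma$. Let
$\chi\in C_c^\infty(O)$ satisfy $0\le\chi\le1$ and $\chi=1$ on a box $O'$ with
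$|O'|\ge(1-\varepsilon)|O|$. For $\varphi_n:=n^{-2}\chi\,\Gamma(nx_1)$, we have
\[
  (\Delta\varphi_n,\partial_t\varphi_n)=(\chi\,\gamma(nx_1),0)+O(1/n).
\]
The segment $[z_1,z_2]$ is a compact subset of $\mathcal C$, so $\varphi_n$ is admissible
for large $n$. Moreover, $z+(\Delta\varphi_n,\partial_t\varphi_n)$ is exactly equal to $z_1$
and to $z_2$ on two open subsets of $O'$, whose measures tend to
$\lambda(1-\varepsilon)|O'|$ and $(1-\lambda)(1-\varepsilon)|O'|$. We add to $\varphi_n$
arbitrary functions that are supported in these two sets and admissible for $z_1$ and $z_2$
respectively. Taking suprema and letting $n\to\infty$ gives
\[
  G(z)\ge(1-\varepsilon)^2\big(\lambda G(z_1)+(1-\lambda)G(z_2)\big).
\]
If $z_i=(u,P_i)$, we argue in the same way with $\varphi_n:=n^{-1}\chi\,\Gamma(nt)$, where
$\Gamma'=\gamma$ and $\gamma$ takes the values $P_1-P$ and $P_2-P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}(ii)]
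Let $c$ be given by \eqref{eq:c}. We show that $G(1,c)=\infty$. Let $r>1$ be close to $1$.
We split $(1,c)$ between $(1,cr^m)$ and $(1,a+\varepsilon)$. We then split $(1,cr^m)$
between $(r,cr^m)$ and $(r\theta_2+\varepsilon,cr^m)$. For small $\varepsilon>0$, all these
points lie in $\mathcal C$. We apply Lemma~\ref{lem:concave} twice, use $G\ge u^p$ and
\eqref{eq:homog}, and let $\varepsilon\to0$. This gives
\[
  G(1,c)\ge\lambda_1\lambda_2\,r^p\,G(1,c)+1-\lambda_1,\qquad
  \lambda_1:=\frac{1-\theta_1}{r^m-\theta_1},\qquad
  \lambda_2:=\frac{1-r\theta_2}{r(1-\theta_2)} .
\]
At $r=1$, both $\lambda_1$ and $\lambda_2$ equal $1$, and their derivatives are
$-\frac m{1-\theta_1}$ and $-\frac1{1-\theta_2}$. By \eqref{eq:identity}, we get
$\lambda_1\lambda_2r^p=1+O((r-1)^2)$, whereas $1-\lambda_1$ is positive and of exact order
$r-1$. This is impossible if $G(1,c)$ is finite.

Hence, in any box $O\Subset Q_T$, there are admissible functions $\varphi$ for which
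\begin{equation}\label{eq:example}
  u:=1+\Delta\varphi,\qquad P:=c+\partial_t\varphi,\qquad\mu:=P/u^m\in(a,b)
\end{equation}
have $\iint_Ou^p$ arbitrarily large. Since $\partial_tu=\Delta P$, this proves the first
assertion.

Let $m=1$. We choose disjoint boxes $O_j\Subset Q_T$ and admissible
$\varphi_j\in C_c^\infty(O_j)$ such that $\iint_{O_j}(1+\Delta\varphi_j)^p\ge1$. Integration
by parts gives
\[
  \iint_{O_j}(1+\Delta\varphi_j)(c+\partial_t\varphi_j)=c\,|O_j| .
\]
By admissibility, the squared $L^2$ norms of $\Delta\varphi_j$ and $\partial_t\varphi_j$ are
thus at most $C|O_j|$. Therefore $\varphi:=\sum_j\varphi_j$ belongs to $\W_2$, and
\eqref{eq:example} defines a solution of \eqref{eq:u} which is not in $L^p(Q_T)$.
\end{proof}

We shall use the following duality identity. Let $\mu$ be smooth, and let $w\in\W_2$ solve
\eqref{eq:w}. For $0<t_0\le T$, let $u$ solve \eqref{eq:u} on $(0,t_0)$ with the coefficient
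$\mu(t_0-t,x)$. Then
\begin{equation}\label{eq:duality}
  \int_\Omega w(t_0)\,u_\init=\int_0^{t_0}\!\!\int_\Omega f(t_0-t,x)\,u(t,x)\,\dd x\,\dd t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:range}(ii)]
Consider the smooth examples \eqref{eq:example} with $m=1$. They satisfy
$\partial_t\varphi-\mu\Delta\varphi=\mu-c$. The right-hand side is bounded by $b$, while
$\|\partial_t\varphi\|_p$ is arbitrarily large when $p\ge p_+$.

Now let $p\le p_-$, so that $p'\ge p_+$, and suppose that a uniform estimate
$\|\partial_tw\|_p\le C\|f\|_p$ holds. We use \eqref{eq:duality} with $t_0=T$, $u_\init=1$
and arbitrary smooth $f$. It gives a uniform bound on $\|u\|_{p'}$ for the examples
\eqref{eq:example}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of the optimality of the constant in Theorem~\ref{thm:sharp}]
Let $p>2$, and suppose that $S$ has norm $K<p-1$ on $L^p(Q_T)$ when $A=-\Delta$. Choose
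$a<b$ with $ab=1$ and $k=\frac1{p-1}$, so that $p=p_+$. Since $kK<1$, equations
\eqref{eq:beltrami} and \eqref{eq:recover} give $\|\partial_tw\|_p\le C\|f\|_p$ uniformly in
$\mu$. This contradicts Theorem~\ref{thm:range}(ii). The case $p<2$ follows by duality. For
$p=2$, every $w\in C_c^\infty(Q_T)$ gives equality in \eqref{eq:sharp}.
\end{proof}

\begin{remark}\label{rem:mass}
For $(u,P)$ as in \eqref{eq:example} with $m=1$, the functions
\[
  u_1:=\frac{bu-P}{b-a},\qquad u_2:=\frac{P-au}{b-a}
\]
are positive and satisfy $\partial_tu_1-a\Delta u_1=-(\partial_tu_2-b\Delta u_2)$. This
common value can be written as $k_2u_2-k_1u_1$, with smooth nonnegative rates $k_i(t,x)$.
Positivity and conservation of mass therefore do not imply a bound in $L^{p_+}(Q_T)$,
already for two species and constant initial data.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{The SKT system with any number of species}

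\begin{proof}[Proof of Proposition~\ref{prop:skt}]
Note that $a>0$ because all $a_{ii}$ are positive. We introduce the new time
$\tau:=\int_0^t\ee^{rs}\,\dd s$ and the functions
\[
  u:=\ee^{-rt}\sum_iu_i,\qquad
  P:=\ee^{-2rt}\sum_i\Big(d_i+\sum_ja_{ij}u_j\Big)u_i .
\]
Summing the equations gives $\partial_\tau u-\Delta P\le0$, and
$au^2\le P\le bu^2+(\max_id_i)\,u$. We choose $b'>b$ with $\Theta_2(p)<a/b'$. For $N$ large
enough, we have $u(0)\le N$ and $P\le b'\max(u,N)^2$. Theorem~\ref{thm:nonlinear}(i), with
$m=2$ and $b'$ in place of $b$, gives a weak-type bound for an exponent larger than $p$.
Hence $u$ is bounded in $L^p$.
\end{proof}

\subsection{Global strong solutions to reaction-diffusion systems}

\begin{proof}[Proof of Proposition~\ref{prop:rd}]
We choose $a<b$ with $a\le d_i\le b$ for all $i$ and $q<p_+$, and we fix $p\in(q,p_+)$. For
$j\ge1$, we replace $f=(f_1,\dots,f_n)$ by $f^j:=f/(1+|f|/j)$. This function is bounded and
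satisfies the same assumptions as $f$. The modified system thus has a global nonnegative
solution $(u_i^j)$, which is bounded on each $Q_T$. The functions
\[
  u:=\sum_i\beta_iu_i^j,\qquad P:=\sum_i\beta_id_iu_i^j
\]
satisfy \eqref{eq:sub} and $au\le P\le bu$. By Theorem~\ref{thm:nonlinear}(i), the $u_i^j$are bounded in $L^p(Q_T)$ uniformly in $j$. The reaction terms are therefore bounded in
$L^s(Q_T)$, where $s:=p/q>1$. By maximal regularity, so are $\partial_tu_i^j$ and
$\nabla^2u_i^j$.

By compactness and a diagonal argument in $T$, a subsequence converges almost everywhere,
and its derivatives converge weakly in each $L^s(Q_T)$. The reaction terms converge almost
everywhere and are bounded in $L^s(Q_T)$, so they converge weakly as well. The limit is the
required solution.
\end{proof}

\subsection{The maximum principle without monotonicity}

\begin{proof}[Proof of Proposition~\ref{prop:abp}]
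We start with necessity. For $p\le1+d/2$, the estimate fails for the heat equation, since
the heat kernel is not in $L^{p'}$ near its pole. For $p\le p_-$, the estimate and
\eqref{eq:duality} would give $\|u\|_{p'}\le C\|u_\init\|_{L^1(\Omega)}$, which contradicts
Theorem~\ref{thm:nonlinear}(ii).

We turn to sufficiency. If $d=1$, we may assume that $\max(3/2,p_-)<p\le2$. The result then
follows from Theorem~\ref{thm:range}(i) and the embedding $\W_p\subset L^\infty(Q_T)$.

Let $d\ge2$ and $p>1+d/2$. We may assume that $\mu$ is smooth. Indeed, if $\mu_j\to\mu$
almost everywhere with $a\le\mu_j\le b$, then the corresponding solutions converge in $\W_2$,
by Theorem~\ref{thm:range}(i) with exponent $2$. By \eqref{eq:duality}, it is enough to bound
in $L^{p'}((0,t_0)\times\Omega)$ the solution $u\ge0$ of \eqref{eq:u}, for smooth
$u_\init\ge0$ with compact support and integral $1$.

The function $W:=\int_0^t\mu u$ is nondecreasing in time, so we can compare it with
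solutions of the heat equation, as is done in \cite{BDD}. Since
$\partial_tW=\mu(\Delta W+u_\init)$ and $\Delta W+u_\init=u\ge0$, the comparison principle
gives
\[
  \int_0^{at}\ee^{s\Delta}u_\init\,\dd s\le W(t)\le\int_0^{bt}\ee^{s\Delta}u_\init\,\dd s .
\]
The Neumann heat kernel is at most $Cs^{-d/2}$ for $s\le bT$. Hence
$W(2t)-W(t)\le Ct^{1-d/2}$ when $2t\le t_0$. We apply \eqref{eq:level} on the time interval
$(t,2t)$ with $\alpha=\beta=0$. Since $\int_\Omega u(t)=1$, we obtain
\[
  a\int_t^{2t}\!\!\int_\Omega u^2\le\int_\Omega u(t)\,\big(W(2t)-W(t)\big)\le Ct^{1-d/2}.
\]
As $1<p'<2$, H\"older's inequality and the conservation of mass give
\[
  \int_t^{2t}\!\!\int_\Omega u^{p'}\le t^{2-p'}\big(Ct^{1-d/2}\big)^{p'-1}
  \le C\,t^{1-(p'-1)d/2}.
\]
The last exponent is positive because $p>1+d/2$. We conclude by summing over
$t=2^{-j}t_0$, $j\ge1$.
\end{proof}

\appendix

\section{The elliptic version of the main inequality}\label{sec:beurling}

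The proof of Proposition~\ref{prop:key} has a direct elliptic analogue, which gives the
bound conjectured in \cite{Iwaniec}. It is not used above. It combines the decomposition of
\cite{OSS} with the reduction of \cite{BMS}, and we make no claim of priority for it. We
write $\partial:=\frac12(\partial_{x_1}-i\partial_{x_2})$. The Beurling-Ahlfors transform
$B$ is the Fourier multiplier on $\R^2$ characterised by $B(\Delta w)=4\partial^2w$.

\begin{proposition}
For $1<p<\infty$, the norm of $B$ on $L^p(\R^2;\C)$ is at most $p^*-1$.
\end{proposition}

\begin{proof}
Let $w\in C_c^\infty(\R^2;\C)$, regarded as a function on a large torus $\mathbb T$, and let
$f:=-\Delta w$. Since $f$ has zero mean, the convex functional
\[
  \psi\mapsto\int_{\mathbb T}\Big(\frac12|\nabla\psi|^2+|\psi|
  -\operatorname{Re}(\bar f\psi)\Big)
\]
is coercive on $H^1(\mathbb T;\C)$. A minimiser satisfies $-\Delta\psi+\sigma=f$, where
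$|\sigma|\le1$ and $\sigma=\psi/|\psi|$ on $E:=\{\psi\ne0\}$. In particular
$\psi\in H^2(\mathbb T)$, so $\nabla^2\psi=0$ almost everywhere outside $E$. The function
$v:=w-\psi$ satisfies $-\Delta v=\sigma$.

We use the first inequality in \eqref{eq:Lambda} on $E$, and the second one outside $E$.
This gives, almost everywhere,
\[
  \Lambda(|\Delta w|,|4\partial^2w|)\ge|\Delta v|^2-|4\partial^2v|^2
  +2\,\mathbf 1_E\operatorname{Re}\big(\bar\sigma\,(-\Delta\psi)\big).
\]
By Plancherel's identity, $|\Delta v|^2-|4\partial^2v|^2$ has zero integral. The integral of
the last term is the limit as $\varepsilon\to0$ of
\[
  2\operatorname{Re}\int_{\mathbb T}
  \frac{\bar\psi}{\sqrt{\varepsilon^2+|\psi|^2}}\,(-\Delta\psi).
\]
This is nonnegative after an integration by parts, because
$z\mapsto\sqrt{\varepsilon^2+|z|^2}$ is convex.

The same argument applies to $w/s$ for all $s>0$. Lemma~\ref{lem:Lp} therefore gives
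$\|4\partial^2w\|_{L^p}\le(p^*-1)\|\Delta w\|_{L^p}$ for $1<p<2$. The functions $\Delta w$
are dense in $L^p(\R^2;\C)$, which proves the result in this range. The case $p=2$ is
Plancherel's identity, and the case $p>2$ follows because $B$ is its own transpose.
\end{proof}

\end{document}
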